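\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\size}[1]{{\left|#1\right|}}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{folding}{Folding Lemma}
\newtheorem*{dense}{Dense Disperser Lemma}
\newtheorem*{conc}{Concentrator Lemma}
\newtheorem*{main}{Explicit Linking Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal shallow superconcentrators in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How few edges suffice to connect any $k$ of $n$ inputs to any $k$ of $n$ outputs by disjoint paths of length at most~$d$? For each $d\geq 4$ the answer is known to be $\Theta(n\lambda_d(n))$, where $\lambda_4(n)=\Theta(\log^* n)$ and the later functions run through the inverse Ackermann hierarchy. The networks behind this answer, found by Dolev, Dwork, Pippenger, and Wigderson in 1983, come from the probabilistic method. We give a deterministic polynomial-time construction which meets the bound at every depth $d\geq 4$. It also yields explicit superconcentrators of linear size and inverse Ackermann depth, which is optimal up to a constant factor and improves on the depth $O(\log\log n)$ obtained from the dispersers of Ta-Shma, Umans, and Zuckerman.
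\end{abstract}

\section{Few edges, few layers, and no coin flips}

A superconcentrator is a network in which any set of inputs can be joined to any equally large set of outputs by vertex-disjoint paths. Valiant \cite{Val75} considered these graphs as a route to circuit lower bounds and discovered that linearly many edges are enough. When the paths must be short, more edges are needed. Dolev, Dwork, Pippenger, and Wigderson \cite{DDPW83} and Pudl\'ak \cite{Pud94} determined how many for every depth from four on. Depth four costs $\Theta(n\log^* n)$ edges, every two further layers replace the overhead by its iterate, and linear size arrives at inverse Ackermann depth.

Their upper bounds rest on random graphs, and they give no efficient way to produce a network which is certain to work. Building shallow superconcentrators explicitly has been a recurring test for expander and extractor constructions \cite{Mes84,Alo86,WZ99,NT99,RVW00,TUZ07}. That line of work reached $n\poly(\log n)$ edges at constant depth, and depth $O(\log\log n)$ at linear size.

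We close the gap between the explicit and the probabilistic bounds at all depths other than two and three. For every fixed $d\geq 4$ we construct in polynomial time a depth-$d$ superconcentrator whose size is within a constant factor of the minimum (Corollary~\ref{cor: depth}). The constant in our size bound is the same for all even~$d$, so we also get linear size at inverse Ackermann depth (Corollary~\ref{cor: linear}).

Section~\ref{sec: notation} fixes notation and Section~\ref{sec: earlier} reviews earlier work. In Section~\ref{sec: tools} we build two kinds of bipartite graphs, and in Section~\ref{sec: linking} we assemble them into networks. The last section describes where the method stops.

\section{Notation for networks and slowly growing functions} \label{sec: notation}

Logarithms are binary, and $[N]=\{1,\dotsc,N\}$. A \emph{network} is a directed acyclic graph with a set of \emph{inputs}, which have no incoming edges, and a disjoint set of \emph{outputs}, which have no outgoing edges. Its \emph{size} is its number of edges, and its \emph{depth} is the length of its longest path. A network with $m$ inputs and $n$ outputs is an \emph{$(m,n)$-superconcentrator} if for all sets $S$ of inputs and $T$ of outputs with $\size{S}=\size{T}$, there are $\size{S}$ vertex-disjoint paths from $S$ to~$T$. When $m=n$ we speak of an \emph{$n$-superconcentrator}. As usual in this subject, a family of networks is \emph{explicit} if a deterministic algorithm prints each member in time polynomial in its number of inputs and outputs.

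The \emph{degree} of a bipartite graph is the largest number of neighbors of a left vertex. A set of left vertices is \emph{matchable} if its members can be assigned distinct neighbors.

For a function $f$ with $f(n)<n$ for all $n\geq 2$, let $f^*(n)$ be the least $j$ such that the $j$-fold iterate satisfies $f^{(j)}(n)\leq 1$. Following \cite{RS03,DL24}, put
\[
\lambda_1(n)=\lfloor\sqrt n\rfloor,\qquad \lambda_2(n)=\lceil\log n\rceil,\qquad \lambda_{d+2}=\lambda_d^*.
\]
For even $d$, an induction shows that $\lambda_d$ is nondecreasing and that
\[
1\leq\lambda_{d+2}(n)\leq\lambda_d(n)\leq\lceil\log n\rceil \qquad (n\geq 2).
\]
Since $\lambda_{d+2}(n)=1+\lambda_{d+2}(\lambda_d(n))$ for $n\geq 2$, another induction shows that for even~$d$ the value $\lambda_d(n)$ does not change when $n$ is rounded up to a power of two. For each fixed odd $d\geq 5$ one has $\lambda_d=\Theta(\lambda_{d-1})$. Finally,
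\[
\alpha(n)=\min\{\text{even } d\geq 4 \colon \lambda_d(n)\leq 6\}
\]
is a version of the inverse Ackermann function, see \cite{DL24}.

\section{Earlier bounds and constructions} \label{sec: earlier}

The following result is our benchmark.

\begin{theorem}[Dolev, Dwork, Pippenger, Wigderson \cite{DDPW83}; Pudl\'ak \cite{Pud94}] \label{thm: benchmark}
For each fixed $d\geq 4$, the least size of an $n$-superconcentrator of depth $d$ is $\Theta(n\lambda_d(n))$. The least depth of a family of linear-size $n$-superconcentrators is $\Theta(\alpha(n))$.
\end{theorem}

The least size is $\Theta(n\log\log n)$ at depth three \cite{AP94} and $\Theta(n\log^2 n/\log\log n)$ at depth two \cite{RT00}. More recently, Drucker and Li \cite{DL24} obtained encoding circuits of size $O(n\lambda_d(n))$ with a constant independent of~$d$, and they noted that linear-size superconcentrators exist at depth~$\alpha(n)$. Li \cite{Li23} treated unequal numbers of inputs and outputs. All of these upper bounds are probabilistic.

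On the explicit side, Gabber and Galil \cite{GG81} achieved linear size at logarithmic depth. Meshulam \cite{Mes84} obtained size $O(n^{3/2})$ at depth two, and Alon \cite{Alo86} obtained $O(n^{4/3})$ at depth three. Wigderson and Zuckerman \cite{WZ99} brought in extractors, reaching size $n^{1+o(1)}$ at depth two and linear size at sublogarithmic depth. After improvements in \cite{NT99,RVW00}, Ta-Shma, Umans, and Zuckerman \cite{TUZ07} reached size $n\poly(\log n)$ at depth two. Two extra layers and linearly many edges shrink the number of terminals by a constant factor, so their result gives linear size at depth $O(\log\log n)$. See also the thesis of Domes \cite{Dom21} on this topic. We know of no earlier explicit family which meets Theorem~\ref{thm: benchmark}.

Our networks follow the recursion of \cite{DDPW83}, with constants tracked in the spirit of \cite{DL24}. That recursion uses random graphs in two places, as dispersers in the innermost two layers and as bounded-degree concentrators in all the others. We cannot match the parameters of either kind of random graph, but it turns out that we do not have to. Any polynomial overhead in the degree of the dispersers disappears under iteration, provided that the degree depends only on the density of the sets being dispersed. The concentrators, in turn, never have to shrink their input set by more than a polylogarithmic factor. Such a factor is a product of constantly many factors, each small enough for exhaustive search.

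\section{Dispersers and concentrators} \label{sec: tools}

We import two constructions. The first is standard: take a power of a constant-degree spectral expander, pass to its bipartite double cover, and apply the expander mixing lemma.

\begin{theorem}[see \cite{GG81,HLW06,Alo21}] \label{thm: expander}
There is an integer $c\geq 2$ with the following property. Given powers of two $V\geq 1$ and $q\geq 2$, one can construct in time $\poly(V,q)$ a bipartite multigraph with $V$ vertices on each side, in which every vertex lies on $\Delta=q^c$ edges, such that the number $e(X,Y)$ of edges between a left set $X$ and a right set $Y$ always satisfies
\[
\size{e(X,Y)-\frac{\Delta\size{X}\size{Y}}{V}}\leq\frac{\Delta}{q}\sqrt{\size{X}\size{Y}}.
\]
\end{theorem}

\begin{theorem}[Ta-Shma, Umans, Zuckerman \cite{TUZ07}] \label{thm: tuz}
Fix $\epsilon>0$. Given powers of two $N\geq 2$ and $K\leq N$, one can construct in time $\poly(N)$ a bipartite graph of degree $\poly(\log N)$ with $N$ left vertices and $\Omega(K/\log^3 N)$ right vertices, in which the neighbors of any $K$ left vertices include all but at most an $\epsilon$ fraction of the right side.
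\end{theorem}

We need to prescribe the number of right vertices. The copying and merging argument which does this is due to Zimand and appears in \cite[Disperser Lemma]{Teu14}.

\begin{folding}
There is an integer $a\geq 1$ with the following property. Given powers of two $N\geq 2$, $K\leq N$, and $M\leq 4K$, one can construct in time $\poly(N)$ a bipartite graph $F(N,K,M)$ of degree $O(\log^a N)$ with $N$ left and $M$ right vertices, in which any $K$ left vertices have at least $31M/32$ neighbors.
\end{folding}

\begin{proof}
Take the graph of Theorem~\ref{thm: tuz} with $\epsilon=1/64$, and say that it has $M_0\geq 1$ right vertices. Replace each of them by $\lceil M/M_0\rceil=O(\log^3 N)$ copies with the same neighbors. There are now $M'\geq M$ right vertices. Partition them into $M$ classes, each of size at least $\lfloor M'/M\rfloor\geq M'/(2M)$, and merge each class into one vertex. A set of $K$ left vertices misses at most $M'/64$ of the copies, and hence at most $M/32$ of the classes.
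\end{proof}

The degree of $F(N,K,M)$ grows with $N$ even when $K$ is a constant fraction of~$N$. We next make it depend on $N/K$ alone. The idea, which comes from Goldreich and Wigderson \cite{GW97} and was developed for extractors in \cite{RVW00}, is to let a short part of each vertex's name choose a step in an expander.

\begin{dense}
Given powers of two $n\geq r\geq 2$, one can construct in time $\poly(n)$ a bipartite graph such that
\begin{itemize}
\item there are $n$ left vertices and $2n/r$ right vertices,
\item the degree is $O(\log^{2a} r)$, and
\item the neighbors of any $n/r$ left vertices include at least $7/8$ of the right side.
\end{itemize}
\end{dense}

\begin{proof}
Put $q=128r$, $\Delta=q^c$, and $Z=4r\Delta$. Then $\log(\Delta Z)=O(\log r)$. If $n<Z$, the graph $F(n,n/r,2n/r)$ already works. Otherwise let $V=n/Z$, and let $H$ be the graph of Theorem~\ref{thm: expander} for $V$ and~$q$. Label the edges at each left vertex of $H$ by~$[\Delta]$.

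The left vertices of our graph are the pairs $(v,z)$, where $v$ is a left vertex of $H$ and $z\in[Z]$. Say that $(v,z)$ \emph{points to} a right vertex $w$ of $H$ if some edge from $v$ to $w$ carries a label which is a neighbor of $z$ in $F(Z,\Delta,\Delta)$. Each pair points to $O(\log^a r)$ vertices, and at most $\Delta Z$ pairs point to any given~$w$. For each $w$, take a separate copy of $F(\Delta Z,2\Delta,8\Delta)$, identify the pairs which point to $w$ with distinct left vertices of this copy, and discard its other left vertices. The union of these copies is our graph. It has degree $O(\log^{2a}r)$ and $8\Delta V=2n/r$ right vertices.

Let $S$ be a set of $n/r=4\Delta V$ pairs. Call $w$ \emph{poor} if fewer than $2\Delta$ members of $S$ point to it, and let $Y$ be the set of poor vertices. Delete from $S$ every pair which points to a poor vertex. At least $2\Delta V$ pairs survive. Let $X$ be the set of those $v$ which occur in at least $\Delta$ surviving pairs. Then $2\Delta V\leq\size{X}Z+\Delta V$, so $\size{X}\geq V/(4r)$.

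No surviving pair points into $Y$. By the property of $F(Z,\Delta,\Delta)$, each $v\in X$ therefore has at most $\Delta/32$ edges into $Y$, and $e(X,Y)\leq\Delta\size{X}/32$. Dividing the inequality of Theorem~\ref{thm: expander} by $\Delta\size{X}$ gives
\[
\frac{\size{Y}}{V}\leq\frac1{32}+\frac1q\sqrt{\frac{\size{Y}}{\size{X}}}\leq\frac1{32}+\frac{2\sqrt r}{128r}\leq\frac3{64}.
\]
If $w$ is not poor, then $S$ misses at most $1/32$ of the right vertices in the copy belonging to~$w$. Altogether $S$ misses at most a $3/64+1/32<1/8$ fraction of the right side.
\end{proof}

We turn to the second kind of graph. Here the degree has to be a constant, but we can afford a right side which is much larger than the sets to be matched.

\begin{definition}
A \emph{$t$-concentrator on $n$ vertices} is a bipartite graph with $n$ left vertices and $n/t$ right vertices in which every set of at most $n/t^{10}$ left vertices is matchable.
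\end{definition}

Small graphs come from Pinsker's counting argument \cite{Pin73}.

\begin{lemma} \label{lem: gadget}
Given powers of two $u\geq 2$ and $\Delta\geq 2u$, one can find in time $2^{O(\Delta^2)}$ a bipartite graph of degree at most $5$ with $\Delta$ left and $\Delta/(2u)$ right vertices, in which every set of at most $\Delta/(4u^2)$ left vertices is matchable.
\end{lemma}

\begin{proof}
Let $m=\Delta/(2u)$, and let each left vertex choose five right vertices independently and uniformly. If Hall's condition fails, then for some $1\leq j\leq m/(2u)$ there are $j$ left vertices whose choices all lie in a set of $j$ right vertices. For a given $j$ this has probability at most
\[
\binom{\Delta}{j}\binom{m}{j}\Bigl(\frac jm\Bigr)^{5j}\leq\Bigl[e^2\cdot 2u\cdot\Bigl(\frac jm\Bigr)^3\Bigr]^j\leq\Bigl(\frac{e^2}{4u^2}\Bigr)^j<2^{-j}.
\]
These probabilities sum to less than one, so a suitable graph exists. To find it, try all $m^{5\Delta}$ choices and test each against all $2^\Delta$ left sets.
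\end{proof}

To enlarge such a graph we place a copy of it at every vertex of an expander, as in the constructions of Tanner \cite{Tan81}, Alon and Capalbo \cite{AC02}, and Capalbo, Reingold, Vadhan, and Wigderson \cite{CRVW02}.

\begin{lemma} \label{lem: stage}
Given powers of two $n\geq u\geq 2$, one can construct a $u$-concentrator on $n$ vertices, of degree at most $10$, in time $\poly(n)\cdot 2^{O(u^{4c})}$.
\end{lemma}

\begin{proof}
Put $q=8u^2$ and $\Delta=q^c$, and note that $q^2\leq u^{10}$. If $n<u^{10}$, only the empty set has to be matched and no edges are needed. If $u^{10}\leq n<\Delta$, apply Lemma~\ref{lem: gadget} with $n$ left vertices and add isolated right vertices.

In the remaining case let $V=n/\Delta$, and let $H$ be the graph of Theorem~\ref{thm: expander} for $V$ and~$q$. Our left vertices are the $n$ edges of~$H$. At each of the $2V$ vertices of $H$, place a copy of the graph of Lemma~\ref{lem: gadget} whose left vertices are the $\Delta$ incident edges. The result has degree at most $10$ and $2V\Delta/(2u)=n/u$ right vertices.

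We claim that for every nonempty set $S$ of at most $n/q^2$ edges of $H$, some vertex of $H$ lies on at least one and at most $2\Delta/q$ edges of~$S$. If not, then the sets $X$ and $Y$ of left and right endpoints of $S$ each have size at most $q\size{S}/(2\Delta)$. This gives the contradiction
\[
\size{S}\leq e(X,Y)\leq\frac{q^2\size{S}^2}{4\Delta V}+\frac{\size{S}}2\leq\frac34\size{S}.
\]

Now take any set of at most $n/u^{10}$ edges. Choose a vertex as in the claim, hand it all the edges of the set which it lies on, remove those edges, and repeat. No vertex is chosen twice, so each receives at most $2\Delta/q=\Delta/(4u^2)$ edges. It can match them within its own copy of the small graph.
\end{proof}

The search in Lemma~\ref{lem: stage} takes polynomial time only when $u$ is a small power of $\log n$. Composition lets us reach any fixed power while keeping a single layer of edges.

\begin{conc}
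For every integer $s\geq 1$ there is a constant $D$ with the following property. Given powers of two $n\geq t\geq 2$, one can construct a $t$-concentrator on $n$ vertices, of degree at most~$D$, in time $\poly(n)\cdot 2^{O(t^{1/s})}$.
\end{conc}

\begin{proof}
Let $J=4cs$. Split $\log t$ as evenly as possible into $j=\min\{J,\log t\}$ positive integers. This writes $t=u_1\dotsm u_j$ as a product of powers of two with $2\leq u_i\leq 2t^{1/J}$. By Lemma~\ref{lem: stage}, construct a $u_i$-concentrator $G_i$ on $n/(u_1\dotsm u_{i-1})$ vertices for each~$i$. Since $u_i^{4c}=O(t^{1/s})$, this fits in the stated time.

Identify the right side of each $G_i$ with the left side of $G_{i+1}$. Our graph joins a left vertex of $G_1$ to a right vertex of $G_j$ whenever a path through $G_1,\dotsc,G_j$ leads from one to the other. Its degree is at most $D=10^J$. Each $G_i$ matches all sets of size at most
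\[
\frac{n}{u_1\dotsm u_{i-1}u_i^{10}}\geq\frac n{t^{10}}.
\]
A set of size at most $n/t^{10}$ can thus be matched through $G_1,\dotsc,G_j$ in turn, and the composition of these injections is a matching in our graph.
\end{proof}

\section{Explicit linking} \label{sec: linking}

As in \cite{DDPW83}, we divide the work among networks which each serve one range of set sizes and pass on a remainder.

\begin{definition}
An \emph{$(n,r,R)$-linker} is a network with $n$ inputs and $n$ outputs with the following property. For all sets $S$ of inputs and $T$ of outputs with $\size{S}=\size{T}\leq n/r$, there are vertex-disjoint paths from $S$ to $T$ which leave fewer than $n/R$ members of $S$ unused.
\end{definition}

An $(n,1,n)$-linker is an $n$-superconcentrator, and so it is an $(n,1,R)$-linker for every~$R$. Linkers can be combined \emph{in parallel}, that is, by identifying their inputs and their outputs while keeping their other vertices apart. An $(n,r,R)$-linker in parallel with an $(n,R,R')$-linker is an $(n,r,R')$-linker, since the second can serve the terminals which the first leaves unused. The sizes add, and the depth is the larger of the two depths.

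Two layers are enough for a greedy routing through dispersers of geometrically decreasing size, as in \cite{WZ99,RT00}. From now on let $b=2a+1$.

\begin{lemma} \label{lem: two}
There is a constant $C$ such that, given powers of two $n,R\geq 2$, one can construct in time $\poly(n)$ an $(n,1,R)$-linker of depth two and size at most $Cn\log^b R$.
\end{lemma}

\begin{proof}
We may assume that $R\leq n$. For each $r=2,4,\dotsc,R$, create a group of $2n/r$ middle vertices. Join the inputs to this group by the graph of the Dense Disperser Lemma, and join the group to the outputs by a reversed copy of the same graph. There are $\log R$ groups, each with $O(n\log^{2a}R)$ edges.

Given $S$ and $T$, go through the groups in order of increasing~$r$. Write $K=n/r$, and suppose that at most $2K$ members of $S$ are unused on arrival at group~$r$, as is the case for $r=2$. As long as at least $K$ members of $S$ are unused, the same is true of $T$. The unused parts of $S$ and $T$ then have at least $(3/4)\cdot 2K>K$ common neighbors in the group, while at most $K$ paths have been routed through it. Hence some common neighbor is free, and we route one more path through it. We leave the group with fewer than $K$ members of $S$ unused. This is the assumption needed for the next group, and after the last group it is the required conclusion.
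\end{proof}

Two further layers pay for the overhead of any linker, as long as the sets are sparse enough.

\begin{lemma} \label{lem: sandwich}
From a $t$-concentrator on $n$ vertices of degree at most $D$ and an $(n/t,1,R)$-linker of depth at most $d$ and size at most $n$, one obtains an $(n,t^{10},R)$-linker of depth at most $d+2$ and size at most $(2D+1)n$.
\end{lemma}

\begin{proof}
Put the concentrator in front of the linker and a reversed copy behind it. Sets $S$ and $T$ of size at most $n/t^{10}$ can be matched to inputs and outputs of the inner linker. That linker connects all but fewer than $n/(tR)\leq n/R$ of them, and the matching edges extend its paths.
\end{proof}

It remains to cover all set sizes with few such networks, and to keep the constants from growing with the depth.

\begin{main}
There are a constant $A$ and a deterministic algorithm which, given powers of two $n,R\geq 2$ and an even $d\geq 4$, constructs an $(n,1,R)$-linker such that
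\begin{itemize}
\item the depth is at most $d$,
\item the size is at most $An\lambda_d(R)$, and
\item the running time is $\poly(n,d)$.
\end{itemize}
Neither $A$ nor the polynomial depends on $n$, $R$, or $d$.
\end{main}

\begin{proof}
Let $D$ be the constant of the Concentrator Lemma for $s=2b$. Choose an integer $A\geq 4$ so large that
\begin{equation} \label{eq: budget}
4D+2+C(30\log A)^b\leq A
\end{equation}
and
\begin{equation} \label{eq: growth}
\Bigl(2y^{1/30}\bigl\lceil 10\log(2y^{b+1})\bigr\rceil^b\Bigr)^{10}<y\qquad\text{for all } y\geq A^{30}.
\end{equation}
This is possible because the left side of \eqref{eq: growth} is $y^{1/3}\poly(\log y)$.

Let $d\geq 2$ be even, and assume that for all powers of two $n,R\geq 2$ we can construct an $(n,1,R)$-linker of depth at most $d$ and size at most $An\lambda_d(R)^b$. For $d=2$ this is Lemma~\ref{lem: two}, since $C\leq A$. We will construct linkers of depth at most $d+2$ and size at most $An\lambda_{d+2}(R)$. These satisfy the assumption for $d+2$, so the depth and size bounds follow by induction. Replacing $R$ by $\min\{R,n\}$, we may assume that $R\leq n$.

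We first choose the ranges. For a power of two $x\geq 2$, let $t(x)$ be the least power of two which is at least $A\lambda_d(x)^b$, and let $g(x)=t(x)^{10}$. Thus $g(x)\leq(2A\lambda_d(x)^b)^{10}$. Taking $y=x$ in \eqref{eq: growth} and using $\lambda_d(x)\leq\log x$ shows that $g(x)<x$ whenever $x>A^{30}$. Next take $y=\max\{\lambda_d(x),A^{30}\}$. Then $g(x)\leq(2y^{b+1})^{10}$, so $\lambda_d(g(x))\leq\lceil 10\log(2y^{b+1})\rceil$, and \eqref{eq: growth} gives
\begin{equation} \label{eq: twice}
g(g(x))<\max\{\lambda_d(x),A^{30}\}.
\end{equation}
Put $R_0=R$ and $R_{i+1}=g(R_i)$, and let $h$ be the least index with $R_h\leq A^{30}$. By \eqref{eq: twice} and the monotonicity of $\lambda_d$, we have $R_{2j}\leq\lambda_d^{(j)}(R)$ whenever $2j<h$. For $j=\lambda_{d+2}(R)$ the right side is at most one, so this $j$ cannot satisfy $2j<h$. Therefore
\[
h\leq 2\lambda_{d+2}(R).
\]

We now build the network. For each $0\leq i<h$ let $t_i=t(R_i)$, so that $R_{i+1}=t_i^{10}<n$. By assumption we can construct an $(n/t_i,1,R_i)$-linker of depth at most $d$ and size at most
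\[
A\cdot\frac n{t_i}\cdot\lambda_d(R_i)^b\leq n.
\]
The Concentrator Lemma and Lemma~\ref{lem: sandwich} turn it into an $(n,R_{i+1},R_i)$-linker $N_i$ of depth at most $d+2$ and size at most $(2D+1)n$. Let $N_h$ be the $(n,1,R_h)$-linker of Lemma~\ref{lem: two}. The parallel combination of $N_h,N_{h-1},\dotsc,N_0$ is an $(n,1,R)$-linker of depth at most $d+2$. By \eqref{eq: budget}, its size is at most
\[
2\lambda_{d+2}(R)\cdot(2D+1)n+C(30\log A)^b\,n\leq An\lambda_{d+2}(R).
\]

Finally, consider the running time. Since $R_i\leq n$, we have $t_i\leq 2A\log^b n$, and so each concentrator takes time $\poly(n)\cdot 2^{O(\sqrt{\log n})}$. The values of $\lambda_d$ up to $n$ can be tabulated in time $\poly(n,d)$. The work outside the recursive calls is therefore at most $p(d)\,n^k$ for a fixed increasing polynomial $p$ and a fixed $k\geq 1$. The recursive calls have $n/t_i$ inputs. Since the $R_i$ strictly decrease, the $t_i$ are distinct powers of two, each at least $4$, and so $\sum_i 1/t_i\leq 1/2$. By induction the total time is at most $2p(d)\,n^k$.
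\end{proof}

Superconcentrators are the case $R=n$.

\begin{corollary} \label{cor: depth}
For every fixed $d\geq 4$ there are explicit $n$-superconcentrators of depth at most $d$ and size $O(n\lambda_d(n))$, which is optimal. For even $d$ and all $n\geq 2$, the size is at most $2An\lambda_d(n)$.
\end{corollary}

\begin{proof}
For even $d$, round $n$ up to a power of two $n'<2n$ and recall that $\lambda_d(n')=\lambda_d(n)$. Construct an $(n',1,n')$-linker and delete the surplus inputs and outputs. For odd $d\geq 5$, use the network of depth $d-1$. Optimality follows from Theorem~\ref{thm: benchmark}.
\end{proof}

Because $A$ is absolute, the depth may grow with~$n$.

\begin{corollary} \label{cor: linear}
There are explicit $n$-superconcentrators of size $O(n)$ and depth at most~$\alpha(n)$.
\end{corollary}

\begin{proof}
Take $d=\alpha(n)$ in the previous proof. The size is at most $12An$, and the time is $\poly(n,d)=\poly(n)$.
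\end{proof}

When there are many more inputs than outputs, most of the ranges can be dropped. This gives an explicit counterpart to the unbalanced networks of Li \cite{Li23}. For example, depth four and linear size suffice when $n\leq m/\lceil\log m\rceil$.

\begin{corollary}
For every even $d\geq 2$ and all $m\geq n\geq 2$ with $m\geq n\lambda_d(m)$, there is an explicit $(m,n)$-superconcentrator of depth at most $d+2$ and size at most $2Am$.
\end{corollary}

\begin{proof}
Round $m$ up to a power of two $m'$, and consider the $(m',1,m')$-linker of depth $d+2$ from the proof of the Explicit Linking Theorem. If $h\leq 2$, its size is at most $Am'$ by \eqref{eq: budget}. Otherwise $R_2>A^{30}$, and \eqref{eq: twice} gives $R_2<\lambda_d(m')\leq m'/n$. In this case $N_1$ and $N_0$ alone form an $(m',R_2,m')$-linker of size at most $Am'$, and it fully connects all pairs of equally large sets of size at most~$n$. In either case, delete the surplus inputs and outputs.
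\end{proof}

\section{What happens below depth four?} \label{sec: limits}

We do not settle the explicit construction problem at depths two and three.

At depth two, Lemma~\ref{lem: two} with $R=n$ only recovers the size $n\poly(\log n)$ of \cite{TUZ07}. The exponent $b$ affects nothing but the constant $A$ once four layers are available, whereas with two layers it appears in the size itself. The optimal construction of \cite{RT00} uses dispersers whose degree and number of right vertices are both within constant factors of the best possible.

At depth three, the optimal construction of \cite{AP94} uses bounded-degree concentrators which shrink their input set by a factor $t$ as large as a power of~$n$. The Concentrator Lemma has constant degree for all $t$, but its search takes polynomial time only for $t\leq\poly(\log n)$. Removing this restriction is closely related to the problem of constructing explicit constant-degree expanders with polynomial imbalance \cite{AK19}.

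\begin{thebibliography}{DDPW83}

\bibitem[Alo86]{Alo86}
N.~Alon. Eigenvalues, geometric expanders, sorting in rounds, and Ramsey theory. \emph{Combinatorica} 6, 1986.

\bibitem[Alo21]{Alo21}
N.~Alon. Explicit expanders of every degree and size. \emph{Combinatorica} 41, 2021.

\bibitem[AC02]{AC02}
N.~Alon and M.~Capalbo. Explicit unique-neighbor expanders. \emph{FOCS}, 2002.

\bibitem[AP94]{AP94}
N.~Alon and P.~Pudl\'ak. Superconcentrators of depths 2 and 3; odd levels help (rarely). \emph{J. Comput. Syst. Sci.} 48, 1994.

\bibitem[AK19]{AK19}
B.~Applebaum and E.~Kachlon. Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error. \emph{FOCS}, 2019.

\bibitem[CRVW02]{CRVW02}
M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. \emph{STOC}, 2002.

\bibitem[DDPW83]{DDPW83}
D.~Dolev, C.~Dwork, N.~Pippenger, and A.~Wigderson. Superconcentrators, generalizers and generalized connectors with limited depth. \emph{STOC}, 1983.

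\bibitem[Dom21]{Dom21}
T.~Domes. \emph{Constructions of bounded-depth superconcentrators}. Bachelor thesis, Charles University, 2021.

\bibitem[DL24]{DL24}
A.~Drucker and Y.~Li. On the minimum depth of circuits with linear number of wires encoding good codes. arXiv:2402.00378, 2024.

\bibitem[GG81]{GG81}
O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{J. Comput. Syst. Sci.} 22, 1981.

\bibitem[GW97]{GW97}
O.~Goldreich and A.~Wigderson. Tiny families of functions with random properties: a quality-size trade-off for hashing. \emph{Random Struct. Algorithms} 11, 1997.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.

\bibitem[Li23]{Li23}
Y.~Li. Secret sharing on superconcentrator. arXiv:2302.04482, 2023.

\bibitem[Mes84]{Mes84}
R.~Meshulam. A geometric construction of a superconcentrator of depth 2. \emph{Theoret. Comput. Sci.} 32, 1984.

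\bibitem[NT99]{NT99}
N.~Nisan and A.~Ta-Shma. Extracting randomness: a survey and new constructions. \emph{J. Comput. Syst. Sci.} 58, 1999.

\bibitem[Pin73]{Pin73}
M.~S. Pinsker. On the complexity of a concentrator. \emph{7th International Teletraffic Congress}, 1973.

\bibitem[Pud94]{Pud94}
P.~Pudl\'ak. Communication in bounded depth circuits. \emph{Combinatorica} 14, 1994.

\bibitem[RT00]{RT00}
J.~Radhakrishnan and A.~Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. \emph{SIAM J. Discrete Math.} 13, 2000.

\bibitem[RS03]{RS03}
R.~Raz and A.~Shpilka. Lower bounds for matrix product in bounded depth circuits with arbitrary gates. \emph{SIAM J. Comput.} 32, 2003.

\bibitem[RVW00]{RVW00}
O.~Reingold, S.~Vadhan, and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. \emph{FOCS}, 2000.

\bibitem[Tan81]{Tan81}
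R.~M. Tanner. A recursive approach to low complexity codes. \emph{IEEE Trans. Inform. Theory} 27, 1981.

\bibitem[TUZ07]{TUZ07}
A.~Ta-Shma, C.~Umans, and D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica} 27, 2007.

\bibitem[Teu14]{Teu14}
J.~Teutsch. Short lists for shortest descriptions in short time. \emph{Computational Complexity} 23, 2014. arXiv:1212.6104.

\bibitem[Val75]{Val75}
L.~G. Valiant. On non-linear lower bounds in computational complexity. \emph{STOC}, 1975.

\bibitem[WZ99]{WZ99}
A.~Wigderson and D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica} 19, 1999.

\end{thebibliography}

\end{document}
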